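\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{The threshold for Sum-of-Squares refutation\\ of random regular NAE-3SAT}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A random $d$-regular instance of NAE-3SAT is unsatisfiable (whp) for $d\ge 8$. Deshpande, Montanari, O'Donnell, Schramm and Sen proved that the basic SDP refutes it exactly when $d>13.5$. Can higher levels of the Sum-of-Squares (SoS) hierarchy do better?

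We show that the threshold stays at $13.5$ all the way up to linear degree: for $d\le 13$, degree-$\Omega(n)$ SoS has a solution satisfying every constraint exactly. The lower bound is deterministic. It holds for every locally sparse instance in which no variable occurs more than $13$ times, whatever the negations, so it also gives the threshold for $2$-coloring random regular $3$-uniform hypergraphs. In the Erd\H{o}s--R\'enyi model we prove a linear degree lower bound up to clause density~$3$, although instances are already unsatisfiable at density~$2.41$.
\end{abstract}

\section{Introduction}

An NAE-3SAT constraint asks that three literals be not all equal. Random instances become unsatisfiable at a constant constraint density, and spectral algorithms certify this at a larger constant density. The basic complexity question is what happens between the two constants.

Deshpande, Montanari, O'Donnell, Schramm and Sen~\cite{DMOSS} answered this for the basic SDP in the regular setting. If every variable occurs $d$ times, a random instance is unsatisfiable for $d\ge8$. An eigenvalue bound refutes it for $d>13.5$, while for $d<13.5$ the SDP fails, even with triangle inequalities.

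The natural test of whether $13.5$ is a real computational barrier is the Sum-of-Squares (SoS) hierarchy. Its degree-$2$ level is the basic SDP, and its degree-$D$ level is an SDP of size $n^{O(D)}$. The general lower bound of Kothari, Mori, O'Donnell and Witmer~\cite{KMOW} needs a pairwise-uniform distribution on the satisfying assignments of a constraint, and NAE-3SAT has none. The analysis of higher degrees, even degree~$4$, was left open in~\cite{DMOSS}. In this paper we determine the threshold at every degree from $2$ to $\Omega(n)$.

\subsection{Our results}

Variables take values $x_v\in\{\pm1\}$, and polynomials are reduced modulo $x_v^2=1$. A clause with literals $y_1,y_2,y_3$ is satisfied if and only if
\begin{equation}\label{eq:nae}
1+y_1y_2+y_1y_3+y_2y_3=(1+y_1y_2)(1+y_1y_3)=0 .
\end{equation}
A \emph{pseudo-solution of degree $D$} is a linear functional $\pE$ on polynomials of degree at most~$D$ such that $\pE1=1$, $\pE[p^2]\ge0$ when $\deg p\le D/2$, and $\pE[hp]=0$ for each clause polynomial~$h$ when $\deg p\le D-2$. If one exists, there is no degree-$D$ SoS refutation, regardless of the size of its coefficients.

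As in~\cite{DMOSS}, a random $d$-regular instance is a random lift of $K_{d,3}$ with independent random negations. We write $n$ for the number of variables, and ``whp'' means with probability $1-o(1)$.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that a random $d$-regular instance of NAE-3SAT satisfies the following whp.
\begin{itemize}
\item For $d<13.5$, it has a pseudo-solution of degree $\lfloor cn\rfloor$.
\item For $d>13.5$, it is refuted by degree-$2$ SoS.
\end{itemize}
\end{theorem}

The second item is from~\cite{DMOSS}; the first is our contribution. Its order of growth is optimal, since degree $O(n)$ refutes every unsatisfiable instance.

Very little randomness is needed. Call a multigraph \emph{$(K,\eps)$-sparse} if every set $U$ of at most $K$ vertices spans at most $(1+\eps)|U|$ edges. The \emph{factor graph} of an instance joins each clause to its variables.

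\begin{theorem}\label{thm:det}
There are absolute constants $c,\eps>0$ such that the following holds for all $K\ge2/c$. Every NAE-3SAT instance in which each variable occurs at most $13$ times, and whose factor graph is $(K,\eps)$-sparse, has a pseudo-solution of degree $\lfloor cK\rfloor$. The negations are arbitrary.
\end{theorem}

Random regular factor graphs are $(\Omega(n),\eps)$-sparse (Lemma~\ref{lem:sparse}). So Theorem~\ref{thm:det} implies Theorem~\ref{thm:main}, and the number $13$ in it cannot be raised. It has three further consequences.

\begin{corollary}\label{cor:all}
\begin{enumerate}
\item Every instance with at most $13$ occurrences per variable and factor graph of girth $g$ requires SoS degree $2^{\Omega(g)}$ to refute.
\item Theorem~\ref{thm:main} also holds for $2$-coloring the $3$-uniform hypergraph of a uniformly random simple $(d,3)$-biregular factor graph.
\item For $d\le13$, in both models, SoS refutations have $2^{\Omega(n)}$ monomials whp.
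\end{enumerate}
\end{corollary}

The method does not depend on regularity. In the Erd\H{o}s--R\'enyi model of density $\alpha$, there are $\lfloor\alpha n\rfloor$ independent clauses, each on three distinct uniformly random variables.

\begin{theorem}\label{thm:er}
There is an absolute constant $c>0$ such that, for $\alpha\le3$, an Erd\H{o}s--R\'enyi instance of density $\alpha$ whp has a pseudo-solution of degree $\lfloor cn\rfloor$, for every choice of negations.
\end{theorem}

With random negations, the first moment method gives unsatisfiability for $\alpha>\log_{4/3}2\approx2.41$. Thus this model too has an interval of densities at which instances are unsatisfiable but need linear SoS degree. We do not determine the sharp threshold in this model.

\section{Methodology and related work}

\subsection{Random solutions on the tree}

The SDP solutions of~\cite{DMOSS} come from Gaussian processes on the infinite tree. We use random \emph{satisfying assignments} of the tree, which are Markov random fields once hidden states are included. The proof has three steps.

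First, suppose that any two far-apart states of such a field are exactly independent. We show in Section~\ref{sec:sos} that this gives a pseudo-solution on every sparse graph. We deform the field to a product measure and prove that the moment matrix is never singular along the way, so it stays positive definite.

Second, we show in Section~\ref{sec:finite} that it suffices to have a field below the Kesten--Stigum bound~\cite{KS}, meaning that the sum of squared correlations at distance $\ell$ decays exponentially in~$\ell$. We insert the clauses in a bounded number of rounds. In each round, the new clauses see slightly perturbed inputs that are exactly uncorrelated with one another. No correlation can then cross two clauses of that round.

Third, we need such a field for $d=13$ (Section~\ref{sec:models}). A satisfied clause has a \emph{lone} literal, which differs from the other two. One would like each variable to be lone in exactly $d/3$ of its clauses, but $13/3$ is not an integer. Plain rounding to $4$ or $5$ gives a transfer eigenvalue $-3/13$, and $24\cdot(3/13)^2>1$ violates the Kesten--Stigum bound. We repair this by correlating the rounding choices of the two non-lone variables in each clause.

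\subsection{Related work}

The degree-$2$ analysis of~\cite{DMOSS} was extended to other CSPs in~\cite{MOP,MOSW}. Brito, Dumitriu and Harris~\cite{BDH} proved the eigenvalue bound for uniformly random biregular graphs and noted its relevance to NAE-3SAT. For higher degrees on sparse graphs, Mohanty, Raghavendra and Xu~\cite{MRX} proved degree-$4$ lower bounds for Max-Cut. Jones et al.~\cite{JPRTX} and Kothari, Potechin and Xu~\cite{KPX} proved lower bounds for independent set. These results are asymptotic in the average degree and do not locate a threshold.

Several ideas below have earlier sources. Bandeira, Banks, Kunisky, Moore and Wein~\cite{BBKMW} showed that \emph{equitable} planted solutions can hide up to the spectral bound, and pointed out the integrality obstruction. Our field for $d=13$ starts from their idea. Closures of small sets in sparse instances go back to~\cite{AR} and are central to the SoS bounds of~\cite{BCK,KMOW}. Theorem~\ref{thm:sos} can be viewed as extending those bounds from pairwise independence within a constraint to pairwise independence at long range. Its continuity argument resembles the usual proof that the Bethe Hessian is positive definite~\cite{WF}. Lemma~\ref{lem:haagerup} is a form of Haagerup's inequality~\cite{Haa}. Removing a closure of the atypical vertices of an Erd\H{o}s--R\'enyi instance also appears in~\cite{CRNPR}.

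\section{Preliminaries on sparse graphs and Markov fields}

\subsection{Factor graphs and closed sets}

Throughout, $G$ is a factor graph, possibly with parallel edges. An edge $e$ at variable $v$ has a sign $\xi_e$ and a literal $y_e=\xi_ex_v$. Besides \emph{ordinary} clauses we allow \emph{short} clauses, which have degree~$2$ and polynomial $1+y_1y_2$. By~\eqref{eq:nae}, if we shorten some clauses by deleting an edge, a degree-$D$ pseudo-solution of the new instance gives a degree-$(D-2)$ pseudo-solution of the old one. We write $e(U)$ for the number of edges spanned by~$U$.

\begin{lemma}\label{lem:sparse}
In each of our random models (with $d$ or $\alpha$ fixed) there is a constant $A$ such that, for every fixed $\eps\in(0,1]$, the factor graph is $(e^{-A/\eps}n,\eps)$-sparse whp.
\end{lemma}
\begin{proof}
Let $k$ be at most a small constant times $n$, and let $j=\lfloor(1+\eps)k\rfloor+1$. Any $j$ given edges are present with probability $O(1/n)^j$. (For the uniform model, work in the configuration model, which is simple with probability $\Omega(1)$.) So the expected number of $k$-sets spanning at least $j$ edges is at most $O(n/k)^k\,O(k/n)^j\le (C(k/n)^\eps)^k$. For large $A$ these terms are at most $2^{-k}$ when $k\le e^{-A/\eps}n$, and each fixed term tends to~$0$.
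\end{proof}

In a $(K,\eps)$-sparse graph with $\eps\le1/2$, call a set $O$ of at most $K$ vertices \emph{closed} if
\[
e(W)-e(O)\le(1+2\eps)\,|W\setminus O|\qquad\text{for all }W\supseteq O\text{ with }|W|\le K.
\]

\begin{lemma}\label{lem:closure}
The empty set is closed. Every set $S$ with $|S|\le K$ lies in a closed set of size at most $2|S|/\eps$.
\end{lemma}
\begin{proof}
The first statement follows from sparsity. For the second, let $O\supseteq S$ maximize $e(O)-(1+2\eps)|O|$ subject to $|O|\le K$. Then $O$ is closed, and $-\eps|O|\ge e(O)-(1+2\eps)|O|\ge-2|S|$.
\end{proof}

\subsection{Fields on the universal cover}

Let $\T$ be the universal cover of $G$, with one tree for each component of~$G$. \emph{Invariant} means invariant under deck transformations. On each tree these form a torsion-free group acting freely with finitely many orbits.

\begin{definition}
Let $\F\subseteq\T$ be an invariant subforest. A \emph{field} on $\F$ is a family of finite-valued random \emph{states} $S_v,S_e$, indexed by vertices and edges and with invariant law, such that:
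\begin{itemize}
\item $S_e$ is a function of $S_v$ for each endpoint $v$ of $e$;
\item the two sides of $e$ are conditionally independent given $S_e$, and different components are independent.
\end{itemize}
It has \emph{range $R$} if $S_v$ and $S_w$ are independent whenever $\dist_\F(v,w)\ge R$. It is \emph{satisfying} if the state of each variable $v$ determines a value $x_v$, the state of each edge $e$ at $v$ determines $y_e=\xi_ex_v$, and every clause of $\F$ is satisfied almost surely.
\end{definition}

A field is determined by the laws of its vertex states, and any invariant family of such laws that agree on the edges generates a field. We use two operations on fields. We may \emph{add noise}, by appending independent finite-valued variables to the vertex states in an invariant way. This preserves the range. We may also \emph{enlarge} by a radius $r\ge1$. The new state of a vertex lists the old states in its radius-$r$ ball in $\F$, and the new state of an edge lists those in the intersection of the two balls. The result is a field of range $R+2r$.

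\subsection{Subcritical models}

Fix a finite set of \emph{labels} with a full-support law $\pi$, and a $\pm1$-valued function $y$ of the label with mean zero. Fix also a symmetric probability density $\psi$ with respect to $\pi^3$, which is positive exactly on the triples whose $y$-values are not all equal.

\begin{definition}
A \emph{$(\pi,\psi)$-model} is a satisfying field on $\T$ with the following properties. Each edge state is a label $\sigma_e\sim\pi$, with $y_e=y(\sigma_e)$. Each vertex state is the tuple of labels on its edges. The labels at each ordinary clause have density~$\psi$.
\end{definition}

Let $\phi$ be a column vector whose entries form an orthonormal basis of the mean-zero functions in $L^2(\pi)$. Write
\[
\phi_e=\phi(\sigma_e),\qquad \Gamma(e,e')=\E[\phi_e\phi_{e'}^\top].
\]
Norms of matrices are operator norms, so $\|\Gamma(e,e')\|\le1$. The pair marginals of $\psi$ are $1+\phi(\sigma)^\top T\phi(\sigma')$ for a symmetric matrix~$T$. By the Markov property,
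\begin{equation}\label{eq:markov}
\Gamma(e,e'')=\Gamma(e,e')\,\Gamma(e',e'')\qquad\text{if $e'$ lies on the path from $e$ to $e''$.}
\end{equation}
Let $\dist(e,e')$ be the number of vertices that this path passes through in going from $e$ to~$e'$.

\begin{definition}
A model is \emph{$(C,\kappa)$-subcritical}, where $\kappa<1$, if for all $e$ and $\ell\ge0$,
\[
W_\ell(e):=\sum_{e':\,\dist(e,e')=\ell}\|\Gamma(e,e')\|^2\le C\kappa^\ell .
\]
\end{definition}

\section{Pseudo-solutions from fields of finite range}\label{sec:sos}

\begin{theorem}\label{thm:sos}
Let $G$ have maximum degree at most $\Delta$ and girth greater than $R\ge2$. Suppose that $G$ is $(K,\eps)$-sparse with $\eps\le1/(18R)$, and that $\T$ carries a satisfying field of range~$R$. If $D=\lfloor\eps^2K/(20\Delta)\rfloor\ge1$, then the instance has a pseudo-solution of degree $2D$.
\end{theorem}

\subsection{Local measures}

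By invariance, the field assigns a law to each vertex of $G$ and a law $\pi_e$ to each edge. Discard states of probability zero, and let $P$ be the product of the vertex laws. Under $P$, the two endpoints of an edge $e$ propose values $s,s'$ for its state. For $u\in[0,1]$ put
\[
\omega_e=1-u+u\,\frac{\one[s=s']}{\pi_e(s)},\qquad
\E_U[f]=\E_P\Big[f\prod_{e\text{ inside }U}\omega_e\Big].
\]
A function \emph{on $S$} is a function of the states of the vertices in~$S$.

\begin{lemma}\label{lem:gate}
Let $O$ be closed, let $O\cup S\subseteq W$ with $|W|\le K$, and let $f$ be a function on $S$. There is a function $f'$ on at most $|S|$ vertices of $O$ such that $\E_W[fh]=\E_O[f'h]$ for all functions $h$ on~$O$. If $S\subseteq O$, we may take $f'=f$.
\end{lemma}
\begin{proof}
Call a vertex \emph{free} if it is outside $O\cup S$. Starting with the graph induced on $W$, we make two kinds of deletion, neither of which changes the weighted expectation of~$fh$.
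\begin{enumerate}
\item Delete a free vertex of degree at most $1$. This is valid because $\omega_e$ averages to $1$ over either endpoint.
\item Delete the edges and interior vertices of a path with $R$ edges whose interior vertices are free and have degree~$2$. Indeed, averaging the product of its weights over the interior gives $1-u^R+u^R\rho$. Here $\rho$ is the joint density, under the field, of the first and last edge states of a lift of the path, relative to the product of their laws. Since the range is $R$, we have $\rho=1$.
\end{enumerate}
Continue until no deletion is possible. Let $Y$ be a connected component of the remaining vertices outside~$O$. Suppose that $m$ remaining edges meet $Y$, that $b$ of them go to $O$, and that $t=|Y\cap S|$. We claim that $t\ge\max(1,b)$.

Let $\gamma=m-|Y|$, so that $\gamma\ge b-1$. If $\gamma<0$, then $b=0$ and $Y$ is a tree. It has a vertex of degree at most~$1$, which cannot be free, so $t\ge1$.

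Now let $\gamma\ge0$. We have $\sum_{v\in Y}(\deg v-2)=2\gamma-b$, and only vertices of $S$ contribute negatively, each at least $-1$. So at most $2\gamma+t$ free vertices have degree $3$ or more. The girth assumption shows that $Y$ is not a cycle of free degree-$2$ vertices. Suppressing all free degree-$2$ vertices therefore leaves at most $2\gamma+2t$ vertices of $Y$ and at most $3\gamma+2t$ edges. Each of these edges represents a path shorter than~$R$. Hence $|Y|\le m\le R(3\gamma+2t)$. Since $O$ is closed,
\[
\gamma\le2\eps|Y|\le(3\gamma+2t)/9,\qquad\text{so}\qquad\gamma\le t/3 .
\]
As $Y$ is nonempty, this forces $t\ge1$. Then $b\le1+\lfloor t/3\rfloor\le t$, proving the claim.

Let $f'$ be the average, over the vertices outside $O$, of $f$ times the weights of the remaining edges that are not inside~$O$. It depends on $S\cap O$ and on at most $\sum_Yb\le|S\setminus O|$ other vertices of~$O$. If $S\subseteq O$, there are no components $Y$, and $f'=f$.
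\end{proof}

For a function $f$ on a set $S$ with $|S|\le\eps K/4$, define $\pE f=\E_Of$, where $O\supseteq S$ is closed and $|O|\le K/2$. Such an $O$ exists by Lemma~\ref{lem:closure}. Applying Lemma~\ref{lem:gate} to the union of two choices shows that the value does not depend on~$O$.

Every function has a unique Efron--Stein expansion $f=\sum_Af^{=A}$ under $P$. Here $f^{=A}$ is a function on $A$ that averages to zero over each vertex of~$A$. For a function on $S$, only sets $A\subseteq S$ occur. Thus $\pE f=\sum_A\pE f^{=A}$, and $\pE$ extends linearly. Since the empty set is closed, $\pE1=1$.

\subsection{Positivity}

\begin{proof}[Proof of Theorem~\ref{thm:sos}]
Let $\mathcal V$ be the span of all functions on at most $D$ vertices. We show that the bilinear form $(p,p')\mapsto\pE[pp']$ on $\mathcal V$ is nondegenerate for every $u<1$. For such $u$ all the weights $\omega_e$ are positive.

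Suppose that $p\ne0$ is orthogonal to all of~$\mathcal V$. Choose an inclusion-maximal set $A$ with $p^{=A}\ne0$. Let $O$ be a closed set containing $A$ and its neighbors, with $|O|\le2(\Delta+1)D/\eps$. Note that $|O|+D\le\eps K/4$.

Write $p$ as a sum of functions on sets $S$ of size at most $D$. Apply Lemma~\ref{lem:gate} to each term, with $W$ a closed set containing $O\cup S$. This gives a function $p'$ on $O$ such that
\[
p'\in\mathcal V\qquad\text{and}\qquad\pE[ph]=\E_O[p'h]\quad\text{for all $h$ on $O$.}
\]
Taking $h=p'$ gives $\E_O[p'^2]=\pE[pp']=0$, so $p'=0$. Therefore $\pE[ph]=0$ for \emph{every} function $h$ on~$O$.

Now take $h=p^{=A}/\prod_{e\text{ meets }A}\omega_e$. In $\pE[p^{=A'}h]$, all weights of edges meeting $A$ cancel. If some vertex of $A$ is not in $A'$, averaging over that vertex gives~$0$. By maximality only the term $A'=A$ remains, and it is strictly positive. This is a contradiction.

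The form depends continuously on $u$, and at $u=0$ it is the inner product of $L^2(P)$. So it is positive definite for all $u<1$, and positive semidefinite at $u=1$.

Take $u=1$ and restrict $\pE$ to polynomials in the values $x_v$. Each $\E_O$ is now supported on configurations in which the endpoints of every edge inside $O$ agree on its state. A clause polynomial vanishes on this support when $O$ contains the clause and its variables. Hence $\pE$ is a pseudo-solution of degree~$2D$.
\end{proof}

\section{Fields of finite range from subcritical models}\label{sec:finite}

\begin{theorem}\label{thm:finite}
For all $\Delta,\pi,\psi,C,\kappa$ there is an $R$ with the following property. Let $G$ have maximum degree at most $\Delta$ and girth greater than $R$, and suppose that no two short clauses share a variable. If $\T$ carries a $(C,\kappa)$-subcritical $(\pi,\psi)$-model, then it carries a satisfying field of range~$R$.
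\end{theorem}

All operators in this section act on $\ell^2$ spaces over the cover. No spectral property of $G$ is used.

\subsection{A norm bound}

\begin{lemma}\label{lem:haagerup}
Let $M$ be a block matrix indexed by edges of $\T$, with each $M(e,e')$ equal to $0$ or to $\Gamma(e,e')$. If $M(e,e')=0$ whenever $\dist(e,e')<\ell_0$, then
\[
\|M\|\le C\sqrt\Delta\sum_{\ell\ge\ell_0}(\ell+1)\kappa^{\ell/2}.
\]
\end{lemma}
\begin{proof}
Root each tree. Classify pairs $(e,e')$ by their distance $\ell$ and by the first index $i$ at which the path $e=e_0,\dots,e_\ell=e'$ is closest to the root. Given $\ell$ and $i$, the edge $e_i$ is determined by $e$, and it is determined by $e'$ up to $\Delta$ choices. By~\eqref{eq:markov} and Cauchy--Schwarz, the contribution of this class to $\langle a,Mb\rangle$ is at most
\[
\Big(\sum|a_e|^2\|\Gamma(e_i,e')\|^2\Big)^{1/2}\Big(\sum|b_{e'}|^2\|\Gamma(e,e_i)\|^2\Big)^{1/2}
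\le(C\kappa^{\ell-i})^{1/2}(\Delta C\kappa^i)^{1/2}\|a\|\,\|b\| .
\]
Now sum over $\ell$ and $i$.
\end{proof}

\subsection{Removing correlations exactly}

The next lemma makes nearly uncorrelated variables exactly uncorrelated. The change must be local and \emph{uniformly} small. Local independent noise alone need not suffice, because the absolute row sums of the covariance may be large. We first apply a polynomial filter. Its effect is so small in $L^2$ that truncating it costs almost nothing.

\begin{lemma}\label{lem:white}
Consider a field of range $R$ on $\F\subseteq\T$, where degrees are at most $\Delta$. Let $(\phi_i)$ be an invariant family of mean-zero real variables, with $\phi_i$ a function of the state at a vertex $v(i)$. Suppose that $|\phi_i|\le b$ and that each vertex carries at most $b$ indices. Suppose that the covariance operator is $I+X$, with $\|X\|\le\delta\le1/100$.

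For every $\eta>0$, after adding noise, there is an invariant family $f_i=\phi_i+l_i+z_i$ such that:
\begin{enumerate}
\item $\E[f_if_j]=0$ for $i\ne j$;
\item $l_i$ and $z_i$ have mean zero, and $|l_i+z_i|\le7\sqrt\delta$;
\item $(z_i)$ depends only on the added noise, and $(l_i)$ has covariance operator of norm at most~$\eta$;
\item $f_i$ is determined by the states within distance $r=r(\Delta,R,b,\delta,\eta)$ of $v(i)$ in~$\F$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call a matrix \emph{local} if its entries vanish beyond a bounded distance in $\F$. All constants and distance bounds will depend only on $\Delta,R,b,\delta,\eta$. The matrix $X$ is local, so its absolute row sums are bounded by a constant $B\ge1$.

\emph{Step 1: a filter.} For a large integer $m$, define the polynomial
\[
q(t)=\Pr\big[\mathrm{Bin}(m,t^2/B^2)\le2m\delta^2/B^2\big],
\]
which has degree at most $2m$ and maps $[-B,B]$ into $[0,1]$. Let $c=2\delta^4/B^4$. By Hoeffding's inequality, $1-q(t)\le e^{-cm}$ for $|t|\le\delta$, and $q(t)\le e^{-cm}$ for $2\delta\le|t|\le B$. Put $Q=q(X)^2(I+X)$. For large $m$ we get
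\begin{equation}\label{eq:filter}
\|q(X)-I\|\le e^{-cm},\qquad\|Q-I\|\le2\delta,\qquad(1+t)q(t)^2\le1+2\delta\ \text{ on }[-B,B].
\end{equation}
Let $L=(q(X)-I)\phi$, so that $\phi+L$ has covariance~$Q$.

\emph{Step 2: truncation.} Each $L_i$ is a finite sum $\sum_ja_j\phi_j$ with $\|a\|_2\le e^{-cm}$. Reveal the vertex states in breadth-first order from $v(i)$. The conditional expectation of $\phi_j$ depends only on the revealed vertex nearest to $v(j)$, and is zero if that vertex is at distance at least~$R$. So revealing $w$ changes the conditional expectation of $L_i$ by at most $2b\sum_{j:\,\dist(w,v(j))<R}|a_j|$. The squares of these bounds sum to $O(e^{-2cm})$, with a constant independent of~$m$. Azuma's inequality gives
\[
\Pr[|L_i|>s]\le2\exp\big(-\Omega(s^2e^{2cm})\big).
\]
Let $l_i$ be $L_i\one[|L_i|\le\delta]$ minus its mean. Then $|l_i|\le2\delta$, and $\|L_i-l_i\|_2\le\exp(-e^{cm})$ for large~$m$.

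The covariances involving $\phi$, $L$ and $l$ vanish beyond distance $(4m+1)R$. Replacing $L$ by $l$ therefore changes a covariance matrix by a matrix with absolute row sums at most $\Delta^{O(mR)}\exp(-e^{cm})$, which tends to~$0$. Fix $m$ so large that the covariance of $l$ has norm at most $\eta$, and the covariance of $\phi+l$ differs from $Q$ by absolute row sums at most $\delta/2$.

\emph{Step 3: noise canceling most of $Q$.} By~\eqref{eq:filter} and the Fej\'er--Riesz theorem, applied with $t=B\cos\theta$, there are real polynomials $p_1,p_2$ with
\[
1+2\delta-(1+t)q(t)^2=p_1(t)^2+(B^2-t^2)\,p_2(t)^2 .
\]
The matrix $B^2I-X^2$ is local and diagonally dominant. It is thus a sum of positive semidefinite rank-one matrices, each supported on one index or on a nearby pair. Consequently $(1+2\delta)I-Q$ is the covariance of a Gaussian family $(Z_i)$ that is a local linear function of independent Gaussians. These can be attached to vertices invariantly, since no deck transformation swaps two indices.

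The variances lie in $[0,4\delta]$; add independent Gaussians to make them all $4\delta$. The correlations are then $\rho_{ij}=-Q_{ij}/(4\delta)$, and $\sum_{j\ne i}\rho_{ij}^2\le1/4$. Put $z_i'=\sqrt{2\pi\delta}\,\mathrm{sgn}(Z_i)$. For $i\ne j$ we have $\E[z_i'z_j']=4\delta\arcsin\rho_{ij}$. Since $|\arcsin\rho-\rho|\le\rho^2$,
\[
\sum_{j\ne i}\big|\E[z_i'z_j']+Q_{ij}\big|\le\delta .
\]
Replace each underlying Gaussian by a normalized sum of many random signs, with $\mathrm{sgn}(0)=0$. The noise becomes finite-valued and the $z_i'$ still have mean zero. There are finitely many orbits of relevant pairs, so the central limit theorem lets us keep the last bound with $3\delta/2$ in place of~$\delta$.

\emph{Step 4: an exact correction.} For $i\ne j$, let $H_{ij}$ be the covariance of $\phi_i+l_i+z_i'$ and $\phi_j+l_j+z_j'$. The matrix $H$ is local, with absolute row sums at most $2\delta$. Independently activate each pair $\{i,j\}$ with probability $|H_{ij}|/(8\delta)$. Call an active pair \emph{isolated} if no other active pair meets it. A union bound shows that $\{i,j\}$ is active and isolated with probability $p_{ij}\ge|H_{ij}|/(16\delta)$.

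On that event, give $z_i''$ and $z_j''$ magnitude $\sqrt{|H_{ij}|/p_{ij}}\le4\sqrt\delta$. Choose their signs using a fresh random bit, so that each is uniform and their product has the sign of $-H_{ij}$. If $i$ is in no isolated pair, set $z_i''=0$. Then $\E z_i''=0$ and $\E[z_i''z_j'']=-H_{ij}$.

Take $z=z'+z''$. Property~2 follows from $2\delta+\sqrt{2\pi\delta}+4\sqrt\delta\le7\sqrt\delta$, and the others hold by construction.
\end{proof}

\subsection{Inserting the clauses}

We now prove Theorem~\ref{thm:finite}. Fix $\delta\le1/100$ small in terms of $\pi$ and $\psi$, as specified after~\eqref{eq:Psi}. Choose $\ell_0$ so that the bound in Lemma~\ref{lem:haagerup} is at most $\delta/2$. We will take $R\ge\ell_0$.

Color the ordinary clauses of $G$ with colors $1,\dots,N$, where $N=N(\Delta,\ell_0)$, so that clauses of the same color are at distance greater than~$\ell_0$. By the girth assumption, the lifted coloring has the same property. Let $\T_k$ be $\T$ with the ordinary clauses of color greater than $k$ removed. Let $\mathbf T_k$ be the block matrix with entry $T$ at each pair of distinct edges of a color-$k$ clause, and $0$ elsewhere.

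Define block matrices $\Gamma_k$ indexed by all edges of~$\T$. Set $\Gamma_0(e,e')=\Gamma(e,e')$ if the variables of $e$ and $e'$ are in the same component of $\T_0$, and $\Gamma_0(e,e')=0$ otherwise. Then set
\[
\Gamma_k=\Gamma_{k-1}+\Gamma_{k-1}\mathbf T_k\Gamma_{k-1}.
\]
Two components of $\T_{k-1}$ are joined by at most one clause. Induction and~\eqref{eq:markov} therefore show that each block $\Gamma_k(e,e')$ is either $0$ or $\Gamma(e,e')$, and that it is $0$ unless the two variables are in the same component of~$\T_k$. By Lemma~\ref{lem:haagerup}, the norms $\|\Gamma_k\|$ are bounded by a constant.

The theorem is the case $k=N$ of the following claim.

\begin{claim}
For all $0\le k\le N$ and $\eta>0$, there is a satisfying field on $\T_k$ whose range is bounded independently of $G$, with these properties. The state of each variable $v$ includes a label $\sigma_e\sim\pi$ with $y(\sigma_e)=\xi_ex_v$ for every edge $e$ of $\T$ at $v$. The matrix $\Sigma_k(e,e')=\E[\phi_e\phi_{e'}^\top]$ satisfies $\|\Sigma_k-\Gamma_k\|\le\eta$.
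\end{claim}
\begin{proof}
For $k=0$, give each component its marginal law under the model. Components have diameter at most~$2$, and $\Sigma_0=\Gamma_0$.

For the inductive step, take a field on $\T_{k-1}$ with a much smaller error $\eta'$. Call an edge \emph{new} if its clause has color~$k$. On new edges, the diagonal blocks of $\Gamma_{k-1}$ are identities, and the blocks between distinct edges of one clause vanish. All other pairs of new edges are at distance at least~$\ell_0$. So the coordinates of the vectors $\phi_e$, for $e$ new, have covariance within $\delta/2+\eta'\le\delta$ of the identity.

Apply Lemma~\ref{lem:white} to these coordinates, with parameter $\eta'$, to get vectors~$f_e$. The matrix $\E[f_e\phi_e^\top]$ is within $\sqrt{\eta'}$ of the identity. Multiply $f_e$ on the left by its inverse, and then put $g_e=f_e-\phi_e$. For small $\eta'$ we have:
\begin{enumerate}
\item[(a)] $\E[f_ef_{e'}^\top]=0$ for distinct new edges $e,e'$.
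\item[(b)] $g_e$ is orthogonal to every function of $\sigma_e$, and its coordinates are at most $8\sqrt\delta$ in magnitude.
\item[(c)] The matrix $F(e',e)=\E[\phi_{e'}f_e^\top]$, with $e'$ arbitrary and $e$ new, is within $O(\sqrt{\eta'})$ in norm of the corresponding columns of $\Sigma_{k-1}$.
\end{enumerate}
Here (c) follows from property~3 of the lemma, Cauchy--Schwarz, and the bound on $\|\Sigma_{k-1}\|$. Enlarge the field so that $f_e$ is a function of the state of its variable, and let $R'$ be the resulting range.

Give each new edge the state $(\sigma_e,f_e)$. Consider a color-$k$ clause with edges $1,2,3$. Give its three edge states the following density with respect to the product of their laws, where $h$ denotes the index other than $i$ and~$j$:
\begin{equation}\label{eq:Psi}
\Psi=\psi(\sigma_1,\sigma_2,\sigma_3)+\sum_{i<j}\Big(g_i^\top Tf_j\,(1-y_iy_h)+\phi_i^\top Tg_j\,(1-y_jy_h)\Big).
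\end{equation}
If $y_1=y_2=y_3$, then $\Psi=0$. Otherwise $\psi$ is bounded below and the sum is $O(\sqrt\delta)$. We choose $\delta$ so that this forces $\Psi\ge0$.

The $(i,j)$ summand averages to zero over edge $i$ and over edge $j$, by~(b). Over edge $h$ it averages to $g_i^\top Tf_j+\phi_i^\top Tg_j$. Hence the pair marginals of $\Psi$ are exactly
\begin{equation}\label{eq:pair}
1+f_i^\top Tf_j .
\end{equation}
Its single-edge marginals are thus correct. We obtain a satisfying field on $\T_k$ in which each component of $\T_{k-1}$ keeps its law.

Consider a path whose interior contains at least two color-$k$ clauses. Take two consecutive ones, and let $e,e'$ be their edges on the stretch between them. By~\eqref{eq:pair}, a function of the state at one end of the path has conditional expectation given $S_e$ that is affine in~$f_e$. The same holds at the other end with $f_{e'}$. By the Markov property and~(a), the two end states are independent.

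Any other path of length at least $2R'+4$ contains a stretch of length $R'$ in $\T_{k-1}$, so its end states are independent too. The new field therefore has range $2R'+4$.

Finally, only paths crossing at most one color-$k$ clause contribute to $\Sigma_k$. By~\eqref{eq:pair},
\[
\Sigma_k=\Sigma_{k-1}+F\,\mathbf T_kF^\top .
\]
With (c), this gives $\|\Sigma_k-\Gamma_k\|=O(\sqrt{\eta'})$. The implied constant does not depend on $G$ or $\eta'$, so we can choose $\eta'$ to make this at most~$\eta$.
\end{proof}

\section{Subcritical models for random instances}\label{sec:models}

\subsection{Short clauses}

At a short clause we always use the following law. The two literals are opposite and uniform. Given the literals, the labels are independent, each with its conditional law under~$\pi$. Call a path \emph{plain} if it passes through no short clause.

\begin{lemma}\label{lem:short}
Let $C\ge2$ and $1/16\le\kappa<1$. Suppose that the sums $W_\ell(e)$, restricted to plain paths, are at most $C\kappa^\ell$. There is an $A=A(\kappa)$ such that, if the short clauses of $\T$ are at pairwise distance greater than $g\ge A\log C$, then the model is $(C',\sqrt\kappa)$-subcritical with $C'=C'(C,\kappa)$.
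\end{lemma}
\begin{proof}
A path through $\ell$ vertices meets $j\le1+\ell/g$ short clauses. It does not branch at them, and their transfer matrices have norm at most~$1$. With $s=\kappa^{-1/4}-1\in(0,1]$, we get
\[
W_\ell(e)\le\sum_{j\le1+\ell/g}\binom\ell jC^{j+1}\kappa^{\ell-j}\le C\Big(\frac{C}{s\kappa}\Big)^{1+\ell/g}\kappa^\ell(1+s)^\ell .
\]
It suffices to have $(C/(s\kappa))^{1/g}\le\kappa^{-1/4}$.
\end{proof}

\subsection{Thirteen occurrences per variable}

A label is a triple $(y,a,t)$, consisting of a literal, a \emph{lone mark} $a\in\{0,1\}$, and a \emph{type} $t\in\{0,1\}$. The vertex laws are as follows.
\begin{itemize}
\item \emph{Variables.} Choose $x_v$ uniformly, and choose a type $t\sim\mathrm{Bernoulli}(1/3)$ shared by all its edges. Mark a uniformly random $4+t$ of the $13$ edges as lone. If the degree is smaller than $13$, sample $13$ marks and discard the extra ones.
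\item \emph{Clauses.} Choose a uniformly random satisfying triple of literals and mark the lone one. The lone edge gets an independent $\mathrm{Bernoulli}(5/13)$ type. The other two edges get $\mathrm{Bernoulli}(4/13)$ types, using one shared draw with probability $3/5$ and independent draws otherwise.
\end{itemize}
Both give the same edge law $\pi$. The literal is uniform and independent of $(a,t)$, and $(a,t)$ equals $(1,1),(1,0),(0,1),(0,0)$ with probabilities $\frac5{39},\frac8{39},\frac8{39},\frac{18}{39}$.

The transfer operator of a vertex is conditional expectation from one of its edges to another. It preserves the even functions $h(a,t)$ and the odd functions $y\,h(a,t)$. In terms of $h$, a variable acts by an operator $V$ on even functions and by $\pm V$ on odd functions, the sign depending on the negations. A clause acts by $T_+$ on even functions and by $T_-$ on odd functions.

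The type of a lone edge is independent of the other two labels. So $T_\pm$ are self-adjoint with range in the span of the orthogonal functions
\[
1,\qquad w=a-\tfrac13,\qquad\tau=(1-a)\big(t-\tfrac4{13}\big).
\]
The nonzero eigenvalues of $T_\pm V$ are therefore those of $T_\pm\bar V$, where $\bar V$ is the compression of $V$ to this span.

At a variable, $\Pr[a'=1\mid a,t]=(4+t-a)/12$. At a clause, $\E[yy'\mid a]=-a$ and $\E[yy'a'\mid a]=-(1-a)/2$, and the two non-lone types have correlation $3/5$. In the basis $(1,w,\tau)$, with images written as columns, this gives $T_+=\diag(1,-\frac12,\frac3{10})$ and
\[
\bar V=\begin{pmatrix}1&0&0\\[2pt]0&-\frac1{13}&\frac9{169}\\[2pt]0&\frac1{12}&\frac{95}{156}\end{pmatrix},\qquad
T_-=\begin{pmatrix}-\frac13&-\frac29&0\\[2pt]-1&\frac56&0\\[2pt]0&0&\frac3{10}\end{pmatrix}.
\]

\begin{lemma}\label{lem:thirteen}
Apart from the eigenvalue $1$ of $T_+V$ on constants, every eigenvalue $z$ of $T_\pm V$ satisfies $24|z|^2<1$.
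\end{lemma}
\begin{proof}
On the span of $w$ and $\tau$, the characteristic polynomial of $T_+\bar V$ is $z^2-\frac{23}{104}z+\frac1{130}$. Both roots lie in $(0,1/5)$.

The characteristic polynomial of $T_-\bar V$, multiplied by $1560$, is
\[
1560z^3+335z^2-55z-12 .
\]
Its discriminant is $-71110175$, so it has one real root $z_0$ and a complex conjugate pair. It is negative at $3/16$ and positive at $1/5$, so $3/16<z_0<1/5$. The product of the roots is $1/130$. Thus the complex roots have squared modulus $1/(130z_0)<16/390<1/24$.
\end{proof}

To get the required positivity of $\psi$, mix the clause law with a small amount of the following law: the literals form a uniform satisfying triple, and the pairs $(a,t)$ are independent of them and of each other. This preserves $\pi$. By continuity it also preserves Lemma~\ref{lem:thirteen}.

Hence there is a $\lambda$ with $24\lambda^2<1$ such that $\|\Gamma(e,e')\|=O(\lambda^{\ell/2})$ along plain paths through $\ell$ vertices. There are $O(24^{\ell/2})$ such paths from each edge, since a variable branches at most $12$ ways and a clause $2$ ways. So the first hypothesis of Lemma~\ref{lem:short} holds with absolute constants $C$ and~$\kappa$.

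\begin{proof}[Proof of Theorem~\ref{thm:det}]
Let $R\ge2$ be given by Theorem~\ref{thm:finite} for $\Delta=13$, these $\pi,\psi$, and the constants $(C',\sqrt\kappa)$ of Lemma~\ref{lem:short}. Take an integer $g\ge\max(R,A\log C)$ and put $\eps=1/(18g)$. By making $c$ small, we may assume $K\ge3g$.

Any two distinct cycles of length at most $g$ are at distance greater than~$g$. Otherwise they would lie in a subgraph with at most $3g$ vertices and more edges than vertices, contradicting sparsity. Delete one edge from each such cycle, making its clause short. The new graph is still $(K,\eps)$-sparse and has girth greater than $g$, and the short clauses in its cover are more than $g$ apart.

By Lemma~\ref{lem:short} the model above is subcritical. Theorem~\ref{thm:finite} gives a satisfying field of range $R$, and Theorem~\ref{thm:sos} gives a pseudo-solution of degree $\Omega(K)$.
\end{proof}

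\begin{proof}[Proof of Corollary~\ref{cor:all}]
By the Moore bound of~\cite{AHL}, a graph of girth at least $g$ and average degree $\bar d\ge2$ has at least $(\bar d-1)^{g/2-1}$ vertices. So girth $g$ implies $(2^{\Omega(g)},\eps)$-sparsity, which gives item~1.

The lower bound in item~2 follows from Theorem~\ref{thm:det} and Lemma~\ref{lem:sparse}. For the upper bound, \cite[Theorem~4]{BDH} shows for $d>3$ that, whp, all $n$ singular values of the variable--clause incidence matrix are at least $\sqrt{d-1}-\sqrt2-o(1)$. A degree-$2$ pseudo-solution would then satisfy
\[
\frac{dn}3=\pE\sum_{\text{clauses}}(y_1+y_2+y_3)^2\ge\big(\sqrt{d-1}-\sqrt2-o(1)\big)^2n ,
\]
which is false for $d>13.5$.

Item~3 follows from the size--degree trade-off of Atserias and Hakoniemi~\cite{AH}. It says that an SoS refutation with $s$ monomials, of degree-$k$ constraints on $n$ Boolean variables, gives one of degree $O(\sqrt{n\log s}+k)$.
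\end{proof}

\subsection{Erd\H{o}s--R\'enyi instances}

It suffices to prove Theorem~\ref{thm:er} for $\alpha=3$. The factor graph then converges locally to a Galton--Watson tree in which each variable has $\mathrm{Poisson}(9)$ further clauses.

Use labels $(y,a)$ with $a\sim\mathrm{Bernoulli}(1/3)$. A clause picks a uniform satisfying triple and marks its lone literal. A variable of degree $k$ picks $x_v$ uniformly, and independently picks exchangeable marks with pairwise correlation
\[
\theta_k=-1/\max(k,11).
\]
This is possible. Rounding $k/3$ at random to a neighboring integer gives a number of marks with variance at most $2/9$, hence correlation at most $-1/k$. We then mix with independent marks.

In the basis $(1,w)$, the transfer matrices are $V_k=\diag(1,\theta_k)$ and the upper left $2\times2$ blocks of $T_\pm$, which we again call $T_\pm$. As before, we mix the clause law slightly to make $\psi$ positive on satisfying triples. The norms $\|\Gamma(e,e')\|$ do not depend on the negations.

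\begin{lemma}\label{lem:moments}
For a sufficiently small amount of mixing, there is a $\kappa_0\in(1/2,1)$ such that, for the root edge of the Galton--Watson tree and all integers $m\ge1$, $\ell\ge0$, we have $\E W_\ell^m\le C_m\kappa_0^{m\ell}$.
\end{lemma}
\begin{proof}
First take $m=1$ and no mixing. Passing through a clause and a variable has expected branching $18$, and size-biasing gives the variable degree $k=2+\mathrm{Poisson}(9)$. Summing the Poisson series gives
\[
0.0836<\E|\theta_k|<0.0837,\qquad\E\theta_k^2<0.00711 .
\]
On even mean-zero functions, the expected sum of squares is multiplied at each such step by $\frac{18}4\E\theta_k^2<1$. On odd functions, it evolves by the positive map $\Phi(X)=18\,\E[V_kT_-^\top XT_-V_k]$. Take
\[
X=\begin{pmatrix}1&-0.105\\-0.105&0.0125\end{pmatrix}\succ0,\qquad\text{so that}\qquad
T_-^\top XT_-\approx\begin{pmatrix}0.053611&0.069491\\0.069491&0.096952\end{pmatrix}.
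\]
The diagonal entries of $X-\Phi(X)$ exceed $0.034$ and $0.00009$, and its off-diagonal entry has magnitude less than $0.0005$. Thus $\Phi(X)\prec X$, and $\E W_\ell$ decays exponentially. The strict inequalities persist under slight mixing. After mixing, the pair marginals of $\psi$ are positive, so $\|T\|<1$.

For higher moments, consider separately the paths leaving the root edge through each endpoint. Choose a large even $L$, and let $A_i$ be the values of $\|\Gamma\|^2$ for the paths through $L$ vertices. There is a $\beta<1$ with $\E\sum_iA_i\le\beta$ and $A_i\le\beta$ for all~$i$. By~\eqref{eq:markov},
\[
W_{\ell+L}\le\sum_iA_iW_\ell^{(i)},
\]
where the $W_\ell^{(i)}$ are independent copies of $W_\ell$, independent of $(A_i)$. The number of terms has all moments finite.

Choose $\kappa_0\in(1/2,1)$ with $\kappa_0^L>\beta$, and induct on~$m$. In the expansion of the $m$th power, the diagonal terms contribute at most $\beta^m\E W_\ell^m$, and the others involve only lower moments. Hence $\E W_{\ell+L}^m\le\beta^m\E W_\ell^m+O_m(\kappa_0^{m\ell})$, which gives the bound.
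\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:er}]
We remove the rare regions where the model fails to be subcritical. Let $r$ be a large integer. Call an edge of $G$ \emph{bad} if its lifts have $W_\ell>\kappa_0^{\ell-r/2}$ for some $\ell\le r$. By Lemma~\ref{lem:moments}, Markov's inequality and local convergence, the limiting fraction of bad edges is at most $(r+1)C_m\kappa_0^{mr/2}$ for every~$m$. This decays faster than any exponential in~$r$.

Consider paths that contain no bad edge. Cutting them into pieces of length $r$ shows that the restricted sums $W_\ell$ are at most $\kappa_0^{-r/2}\kappa_0^{\ell/2}$. For these constants, Lemma~\ref{lem:short} requires a spacing $g=O(r)$, and we take $g\ge4$. Put $\eps_1=1/(4g)$. By Lemma~\ref{lem:sparse}, $G$ is whp $(K_1,\eps_1)$-sparse with $K_1=e^{-O(r)}n$.

Fix $r$, and then $\Delta$, so large that whp fewer than $\eps_1K_1/20$ variables meet a bad edge or have degree greater than~$\Delta$. Let $R\ge g$ be given by Theorem~\ref{thm:finite} for this $\Delta$ and the constants that Lemma~\ref{lem:short} provides. Whp only $o(n)$ variables lie on cycles of length at most~$R$. By Lemma~\ref{lem:closure}, all these variables lie in a set $O$ that is closed with respect to $(K_1,\eps_1)$ and has $|O|\le K_1/5$. Let $B$ be the set of variables that belong to $O$ or occur in a clause of~$O$.

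The clauses of $O$ are satisfiable. Indeed, among any $j\ge1$ of them some variable occurs only once, since otherwise $3j$ edges would lie on at most $5j/2\le K_1$ vertices. Remove a clause with such a variable, satisfy the rest by induction, and use that variable to satisfy the removed clause. Fix such an assignment on~$B$.

Let $G'$ be $G$ with $O\cup B$ removed. Since $O$ is closed, adding fewer than $2g$ vertices to $O$ cannot add more edges than vertices. It follows that each remaining clause loses at most one variable, because a violation would use at most $3$ vertices outside~$O$. Regard the clauses that lose a variable as short. Two short clauses are at distance greater than $g$ in $G'$, because a violation would use at most $g+3$ vertices outside~$O$.

Every variable of $G'$ keeps all of its edges, so we can keep its law. The graph $G'$ has no bad edge, maximum degree at most $\Delta$, and girth greater than~$R$. Lemma~\ref{lem:short} and Theorem~\ref{thm:finite} give a satisfying field of range $R$ on its cover. By Lemma~\ref{lem:sparse}, $G'$ is whp $(\Omega(n),1/(18R))$-sparse, so Theorem~\ref{thm:sos} gives a pseudo-solution of degree $\Omega(n)$ for~$G'$. Together with the assignment on $B$, and by~\eqref{eq:nae}, this is a pseudo-solution of degree $\Omega(n)$ for the original instance.
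\end{proof}

\section{Conclusions}

For random regular NAE-3SAT, raising the SoS degree from $2$ to $\Omega(n)$ does not move the refutation threshold. Some questions remain.
\begin{itemize}
\item What is the SoS threshold in the Erd\H{o}s--R\'enyi model? We did not optimize the density~$3$. Any better model with the properties in Section~6.3 would improve it.
\item Is there a converse to our construction? That is, if every constant degree fails at density $\alpha$, is there a subcritical model at each smaller density?
\item The constant $c$ that our proof gives is extremely small. How large is the true refutation degree for $8\le d\le13$?
\end{itemize}

\end{document}
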